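\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,esint}
\usepackage[margin=24mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Lip}{Lip}

\title[Closed forms with a rank constraint]{The strong $L^p$-closure of smooth closed forms with a rank constraint and of forms with finitely many Hopf singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the strong $L^p$-closure of the smooth closed decomposable $k$-forms on a ball, for every dimension, every degree $k\ge2$ and every $1\le p<\infty$. We do the same for closed $2$-forms of rank at most $2r$. Every closed $L^p$ form that satisfies the constraint almost everywhere lies in this closure, except for even $k$ and one window of exponents, where helicity is the only obstruction. We then show that integer helicity characterizes the strong limits of constrained forms with finitely many integer Hopf singularities. This answers, for $2$-forms, a question of Caniato and Gaia. Finally, we identify the weak sequential closure for all noncritical exponents $p>1$.
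\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notation and conventions}
The domain $D$ is the open unit ball or the open unit cube centred at the origin of $\R^m$, and $1\le p<\infty$. Powers of forms are exterior powers. We treat two pointwise constraints together.
\begin{itemize}
\item[(S)] Here $k\ge2$, $r=1$, and $\cC\subset\Lambda^k\R^m$ is the cone of decomposable $k$-covectors. We let $Y=S^k$, with its round volume form $\omega$ of total mass $1$, and $\omega_0$ is the volume form of $\R^k$.
\item[(P)] Here $k=2$, $r\ge1$, and $\cC=\{\xi\in\Lambda^2\R^m:\xi^{r+1}=0\}$ is the cone of $2$-covectors of rank at most $2r$. We let $Y=\CP^r$, with its Fubini--Study form $\omega$ of integral $1$ on lines, and $\omega_0=\sum_i dx^i\wedge dt^i$ on $\R^{2r}$.
\end{itemize}
We assume $m>kr$. In both cases $\cC$ is closed and consists of the pullbacks of $\omega_0$ by linear maps $\R^m\to\R^{kr}$. In particular $u^*\omega$ is closed and $\cC$-valued for every smooth map $u:D\to Y$. We set
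\[
n:=k(r+1),\qquad p_*:=\frac{n-1}{k}=r+1-\frac1k,
\]
and we single out the condition
\begin{equation}\tag{H}
k\text{ is even},\qquad m\ge n,\qquad p\ge p_*.
\end{equation}

We write $\Omega_p$ for the $k$-forms in $L^p(D)$ that are closed in the sense of distributions, and $\Omega_p(\cC)$ for those with values in $\cC$ almost everywhere. The set $\Omega_{\sm}(\cC)$ consists of the closed $\cC$-valued forms that are smooth on $\overline D$.

Suppose that (H) holds. There is a bounded linear operator that assigns to $F\in\Omega_p$ a potential $A\in W^{1,p}(D)$ with $dA=F$ \cite{IL}. An \emph{$n$-cube} is a closed $n$-dimensional cube $\sigma\subset D$ with edges parallel to the axes. The words ``almost every $n$-cube'' refer to its centre and side length, for each choice of $n$ coordinate directions. For almost every $n$-cube the \emph{helicity}
\[
H(F,\sigma):=\int_{\partial\sigma}A\wedge F^r
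\]
is well defined (Section 2.1). We let $\Omega_{p,0}$, respectively $\Omega_{p,H}$, be the set of $F\in\Omega_p$ for which $H(F,\sigma)$ is zero, respectively an integer, for almost every $n$-cube. When (H) fails we set $\Omega_{p,0}:=\Omega_p$.

Constants denoted by $C$ depend only on $m,k,r,p$. Further dependences are shown by subscripts.

\subsection{Aim of the paper and related literature}
Caniato \cite{Ca} proved that an $L^p$ vector field on $B^3$ is a strong limit of fields with finitely many integer singularities exactly when its fluxes through generic cubes are integers. The weak closure of this class is due to Petrache and Rivi\`ere \cite{PR}. Caniato and Gaia \cite{CG} extended both results to $(m-1)$-forms in $\R^m$. One reason for studying these classes is that they contain the forms $u^*\omega$ associated with sphere-valued Sobolev maps. In these works the approximating forms obey only a linear equation away from their singular points.

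For $2\le k\le m-2$ the forms $u^*\omega$ also satisfy a nonlinear equation: they are decomposable. A new kind of singularity appears as well, measured by the Hopf invariant instead of the degree. Caniato and Gaia \cite[Section 1.2]{CG} introduced the class of $k$-forms on $\R^{2k}$ with integer helicities, and asked whether their strong and weak closure theory carries over to it. The main difficulty is present even without singularities.

\medskip
\noindent\emph{Is every closed $L^p$ form with values in $\cC$ a strong limit of smooth closed forms with values in $\cC$?}
\medskip

A smooth closed decomposable form defines, away from its zeros, a foliation with an invariant transverse volume. In case (S), the question is therefore whether rough measured foliations can be smoothed. For $k=2$ and $m=4$ the equations $dF=0$, $F\wedge F=0$ read
\begin{equation}\label{faraday}
\operatorname{div}B=0,\qquad\partial_tB+\operatorname{curl}E=0,\qquad E\cdot B=0.
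\end{equation}
This is the electromagnetic part of ideal magnetohydrodynamics; see \cite{FLS}.

Convolution does not preserve $\cC$. Fast oscillations cannot remove the resulting error in $F^{r+1}$, because this quantity is weakly continuous on bounded sets of closed forms. For large $m$ there are also more equations than unknown functions. Moreover, the analogous statements for maps are false. Smooth maps are not dense in $W^{1,q}(D,Y)$ if $q<m$ and $\pi_{\lfloor q\rfloor}(Y)\ne0$ \cite{Be1}. Goldstein and Haj\l asz \cite{GH} found $C^1$ maps whose derivative has rank at most $3$ and which are not uniform limits of $C^2$ maps with the same property. We know of no earlier strong approximation theorem for closed forms when $\cC\ne\Lambda^k\R^m$.

The use of Hopf invariants of slices to describe singularities goes back to Hardt and Rivi\`ere \cite{HR}. Bethuel \cite{Be2}, and then Detaille and Van Schaftingen \cite{DVS}, showed that such singularities obstruct even the weak approximation of maps into even spheres when $q=kp_*$. See \cite{CO} for a recent account.

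Our main tool comes from quantitative topology: the linear nullhomotopy theorem of Berdnikov and Manin \cite{BM}. The idea of realizing a large multiple of a form by a Lipschitz map, one skeleton at a time, is that of Manin's shadowing principle \cite{Ma}. That principle concerns bounded forms and yields weak approximation, and it is the closest precedent for Theorem \ref{T3} below. The rounding of cochains is in the spirit of \cite{CDMW}. The division into good and bad cubes follows \cite{Be1,Ca}.

\subsection{Statement of the main results}
The first theorem answers the question above for all exponents.

\begin{thm}\label{T1}
For every $1\le p<\infty$,
\[
\overline{\Omega_{\sm}(\cC)}^{\,L^p}=\Omega_p(\cC)\cap\Omega_{p,0}.
\]
Every element of this set is a strong limit of forms $N_i^{-1}u_i^*\omega$, with $N_i\in\mathbb N$ and $u_i\in C^\infty(\overline D,Y)$.
\end{thm}

\begin{cor}\label{C1}
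The set $\Omega_{\sm}(\cC)$ fails to be strongly dense in $\Omega_p(\cC)$ if and only if
\[
k\text{ is even},\qquad m\ge k(r+1),\qquad r+1-\tfrac1k\le p<r+1.
\]
\end{cor}

For example, every $L^p$ solution of \eqref{faraday} is a strong limit of smooth solutions if $p<3/2$ or $p\ge2$. For $3/2\le p<2$ this holds exactly when the magnetic helicity balance $H(F,\sigma)=0$ is satisfied on almost every space-time cube.

\begin{rem}
Take $p=1$ in case (S). A form in $\Omega_1(\cC)$ is an $(m-k)$-dimensional cycle with absolutely continuous mass and simple orientation. By the coarea formula, $N^{-1}u^*\omega$ is a superposition without cancellation of the disjoint smooth submanifolds $u^{-1}(y)$. So every such cycle is a limit \emph{in mass} of cycles that decompose into integral currents. This is an approximate form of the decomposition asked for in Morgan's problem \cite[Problem 3.8]{Br}.
\end{rem}

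\begin{dfn}
Let $k$ be even and $m=n$. A form $F\in\Omega_p(\cC)$ has \textbf{finitely many integer Hopf singularities} if it is smooth outside a finite set and has integer helicity on the small spheres around each point of that set. We denote this class by $\Omega_{p,R}(\cC)$.
\end{dfn}

\begin{thm}\label{T2}
Let $k$ be even, $m=n$ and $p\ge p_*$. Then
\[
\overline{\Omega_{p,R}(\cC)}^{\,L^p}=\Omega_p(\cC)\cap\Omega_{p,H}.
\]
If $k=2$, the right-hand side is all of $\Omega_{p,H}$.
\end{thm}

Under weak convergence the pointwise constraint is lost, and only the helicity survives.

\begin{thm}\label{T3}
Let $1<p<\infty$, and assume $p>p_*$ if \textup{(H)} holds. Then the weak sequential closure of $\Omega_{\sm}(\cC)$ in $L^p$ is $\Omega_{p,0}$.
\end{thm}

Thus every closed $L^p$ form of odd degree is a weak limit of smooth closed decomposable forms. For even degree and $p\ge2$, the weak limits are exactly the closed forms with $F\wedge F=0$.

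\begin{cor}\label{C2}
Assume \textup{(H)}. Then $\Omega_{p,H}$ is strongly closed. It is weakly sequentially closed if and only if $p>p_*$.
\end{cor}

\begin{rem}
In \cite{CG} one has $r=1$ and $m=2k$, and integrality is required for every centre and almost every side length. This implies our condition. Parts (2) and (3) of Lemma \ref{Lhel} also hold for cubes with a fixed centre, with the coarea formula in place of Fubini's theorem. Hence Corollary \ref{C2} applies to their class for every even $k$. For $k=2$, Theorem \ref{T2} shows that the two classes coincide, and it is the exact counterpart of the theorem of \cite{Ca}.

Two questions are left open. For even $k\ge4$, we do not strongly approximate the nondecomposable members of the class of \cite{CG}. We also do not identify the weak closure in Theorem \ref{T3} when (H) holds with $p=p_*$.
\end{rem}

Here is the plan of the proof. Section 2 collects the facts we need about helicity and about $Y$. In Section 3 we replace $F$ by a smooth closed form $\Phi$ that is locally constant and $\cC$-valued on most cubes of a fine grid, the good cubes. On the remaining cubes $\Phi$ violates the constraint, but $\Phi^{r+1}$ is the coboundary of a small cochain. In Section 4 we approximate $\Phi$ on the good cubes by $N^{-1}u^*\omega$, where $u$ is a rapidly oscillating periodic map. In Section 5 we extend $u$ across the bad cubes. The factor $N^{-1}$ makes all torsion obstructions negligible, and the small cochain controls the Hopf obstruction. The theorems follow in Section 6. Two linear lemmas are proved in Appendix A.

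\section{Basics on helicity and on Lipschitz maps into $Y$}

\subsection{Helicity}
Assume (H), and put $S(F,F'):=\sum_{i=0}^rF^i\wedge(F')^{r-i}$. Let $A,A'$ be smooth $(k-1)$-forms with differentials $F,F'$, and let $T=\sum_{i=0}^{r-1}F^i\wedge(F')^{r-1-i}$. Since $k$ is even,
\[
A'\wedge(F')^r-A\wedge F^r=(A'-A)\wedge S(F,F')-d(A\wedge A'\wedge T).
\]
Hence, for every $n$-cube $\sigma$,
\begin{equation}\label{diff}
\int_{\partial\sigma}A'\wedge(F')^r-\int_{\partial\sigma}A\wedge F^r=\int_{\partial\sigma}(A'-A)\wedge S(F,F').
\end{equation}
Let $\tau$ be a cube of dimension $n-1$ and side $h$. The inequality $p\ge p_*$ says precisely that $W^{1,p}(\tau)\subset L^{p/(p-r)}(\tau)$. The embedding is compact if $p>p_*$. By H\"older's inequality,
\begin{equation}\label{sob}
\int_\tau|\beta|\,|S(F,F')|\le Ch^n\Big(\fint_\tau h^{-p}|\beta|^p+|\nabla\beta|^p\Big)^{1/p}\Big(\fint_\tau|F|^p+|F'|^p\Big)^{r/p}.
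\end{equation}

We use two consequences of the theorems of Fubini and Fatou. If $g_i\to0$ in $L^1_{\rm loc}$, then a subsequence tends to $0$ in $L^1(\partial\sigma)$ for almost every $\sigma$. If $(g_i)$ is bounded in $L^1$, then $\liminf_i\int_{\partial\sigma}|g_i|<\infty$ for almost every $\sigma$.

Given $A\in W^{1,p}$, call $\sigma$ \emph{regular} for $A$ if there are smooth forms $A_i$ with $A_i\to A$ and $\nabla A_i\to\nabla A$ in $L^p(\partial\sigma)$. Almost every cube is regular, as one sees by mollification. By \eqref{sob}, $H(F,\sigma)$ is defined on regular cubes, and \eqref{diff} holds on every cube that is regular for both $A$ and $A'$.

\begin{lem}\label{Lhel}
Assume \textup{(H)} and let $F,F_i\in\Omega_p$.
\begin{enumerate}
\item For almost every $\sigma$, $H(F,\sigma)$ does not depend on the potential. It equals $\int_\sigma F^{r+1}$ if $p\ge r+1$. It equals the classical helicity of $F|_{\partial\sigma}$ if $F$ is smooth near $\partial\sigma$.
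\item If $F_i\to F$ strongly, then along a subsequence $H(F_i,\sigma)\to H(F,\sigma)$ for almost every $\sigma$.
\item If $F_i\rightharpoonup F$ and $p>p_*$, then for almost every $\sigma$ there is a subsequence along which $H(F_i,\sigma)\to H(F,\sigma)$.
\item If $F\in\Omega_{p,H}$, then $F^{r+1}=0$ almost everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F_\epsilon$ be the mollifications of $F$. Along a sequence $\epsilon\to0$, and for almost every $\sigma$, the number $H(F,\sigma)$ is the limit of $H(F_\epsilon,\sigma)=\int_\sigma F_\epsilon^{r+1}$. This gives (1).

For (2) and (3), use the linear operator of \cite{IL} to choose potentials $A_i$ that converge to $A$ in $W^{1,p}$, strongly or weakly. Then (2) follows from \eqref{diff} and \eqref{sob}. In (3) we have $A_i\to A$ in $L^p$. So for almost every $\sigma$ a subsequence is bounded in $W^{1,p}$ of each face and converges there in $L^p$. It then converges in $L^{p/(p-r)}$ by compactness, and \eqref{diff} applies.

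For (4), let $x_0$ be an $L^p$-Lebesgue point of $F$. The forms with coefficients $F^\epsilon(x)=F(x_0+\epsilon x)$ converge in $L^p(D)$ to the constant $F(x_0)$, and their helicities lie in $\epsilon^{-n}\Z$. A convergent sequence of such numbers, with $\epsilon\to0$, has limit $0$. By (2), $\int_\sigma F(x_0)^{r+1}=0$ for almost every $\sigma$.
\end{proof}

\subsection{Lipschitz maps into $Y$}
A \emph{flat form} on a cube is a bounded form with bounded distributional differential. Flat forms can be multiplied, restricted to faces and pulled back by Lipschitz maps, with the expected $L^\infty$ bounds. They satisfy Stokes' theorem and compute real cohomology; see \cite{Wh} and \cite[Section 2]{BM}. A flat form on a cubical complex is a compatible family of flat forms on its cells. Identity \eqref{diff} holds for flat forms on $\partial\sigma$, with the same proof.

The manifold $Y$ is $(k-1)$-connected, and integration of $\omega$ identifies $\pi_k(Y)$ with $\Z$. If $k$ is even, the Hopf invariant
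\[
\cH([u])=\int_{S^{n-1}}\alpha\wedge(u^*\omega)^r,\qquad d\alpha=u^*\omega,
\]
is a homomorphism $\pi_{n-1}(Y)\to\Z$. Its kernel is finite and its image is $\kappa\Z$, with $\kappa\in\{1,2\}$. All other homotopy groups of $Y$ are finite. These facts follow from Serre's theorem \cite{Se} and, in case (P), from the fibration $S^{2r+1}\to\CP^r$.

\begin{thm}[Berdnikov--Manin]\label{TBM}
Let $2\le j\le m$. Every nullhomotopic $L$-Lipschitz map $\partial[0,1]^j\to Y$ has a $C(L+1)$-Lipschitz extension to $[0,1]^j$.
\end{thm}

Indeed, by \cite[Theorem A(iii)]{BM}, nullhomotopic $L$-Lipschitz maps from a finite complex $X$ to a scalable space $Y$ have $C(X,Y)(L+1)$-Lipschitz nullhomotopies. Spheres and complex projective spaces are scalable \cite[Section 1.2]{BM}.

For $\gamma\in\pi_j(Y)$ we set $\|\gamma\|=|\gamma|^{1/k}$ if $j=k$, and $\|\gamma\|=|\cH(\gamma)|^{1/n}$ if $k$ is even and $j=n-1$. In all other cases we set $\|\gamma\|=0$. The constructions in the next lemma go back to Gromov \cite{Gr}.

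\begin{lem}\label{Lins}
Let $2\le j\le m$, let $u:[0,1]^j\to Y$ be $L$-Lipschitz and let $\gamma\in\pi_j(Y)$. There is a $C(L+1+\|\gamma\|)$-Lipschitz map that has the same boundary values as $u$ and whose class relative to the boundary differs from that of $u$ by $\gamma$.
\end{lem}

\begin{proof}
Let $\lambda(\gamma)$ be the infimum of the Lipschitz constants of the representatives $([0,1]^j,\partial[0,1]^j)\to(Y,y_0)$ of $\gamma$. We can compress $u$ into an outer shell, follow a geodesic from its central value to $y_0$ in a middle shell, and put a representative of $\gamma$ in the inner cube. So it suffices to prove $\lambda(\gamma)\le C(1+\|\gamma\|)$.

This is trivial if the group is finite. For $j=k$, place $|\gamma|$ rescaled copies of a generator or of its inverse in the cells of a subdivision of the cube.

Let $k$ be even and $j=n-1$. Placing two representatives in suitable subcubes along the diagonal shows that $\lambda$ is subadditive. Let $W\subset(S^k)^{r+1}$ be the set of points with at least one coordinate equal to the base point. There is a Lipschitz map $g:W\to Y$ that pulls $[\omega]$ back to the sum $\sum x_i$ of the $r+1$ generators of $H^k(W)$. In case (S) it is the folding map. In case (P) it comes from cellular approximation in $\CP^\infty$, since $\dim W=2r$.

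Let $f_\ell:([0,1]^k,\partial[0,1]^k)\to(S^k,*)$ be $C\ell$-Lipschitz and of degree $\ell^k$. The restriction of $g\circ(f_\ell\times\dots\times f_\ell)$ to $\partial[0,1]^n$ defines a class $\gamma_\ell$ with $\lambda(\gamma_\ell)\le C\ell$. By the cup product description of the Hopf invariant,
\[
\cH(\gamma_\ell)=\Big\langle\big(\ell^k\textstyle\sum x_i\big)^{r+1},[(S^k)^{r+1}]\Big\rangle=(r+1)!\,\ell^n.
\]
Write $|\cH(\gamma)|=a+(r+1)!\sum_ia_i2^{ni}$, with $0\le a<(r+1)!$ and $0\le a_i<2^n$. Then $\gamma$ differs from $\pm\sum a_i\gamma_{2^i}$ by an element of a fixed finite set. Hence $\lambda(\gamma)\le C+C\sum a_i2^i\le C(1+\|\gamma\|)$.
\end{proof}

\section{Choice of the cubic decompositions}
Cells are closed, and $\delta$ denotes the cellular coboundary.

\begin{dfn}\label{Dconf}
A \textbf{configuration} of mesh $h$ consists of the following data.
\begin{enumerate}
\item A contractible complex $K$ made of finitely many $m$-cubes of a grid $a+h\Z^m$, and a subcomplex $G$ that is a possibly empty union of pairwise disjoint rectangular boxes. The $m$-cubes of $G$ are called \emph{good}, and the other $m$-cubes of $K$ are called \emph{bad}.
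\item A smooth closed $k$-form $\Phi$ near $K$. On each box of $G$ it equals a constant $P^*\omega_0$, where $P:\R^m\to\R^{kr}$ is linear and onto, and $|P|^k\le C|P^*\omega_0|$.
\item If (H) holds, a real $(n-1)$-cochain $\theta$ and an integer $n$-cochain $\nu$ on $K$, both zero on $G$, such that
\begin{equation}\label{cob}
\int_\sigma\Phi^{r+1}=\delta\theta(\sigma)+\nu(\sigma)\qquad\text{for every $n$-cell }\sigma.
\end{equation}
If (H) fails we set $\theta=0$ and $\nu=0$, and we do not require \eqref{cob}.
\end{enumerate}
The \emph{weight} of a cell $\tau$ is
\[
\Lambda_\tau:=h+\sup_\tau|\Phi|+h^{-k}\max_{\tau'\subset\tau}|\theta(\tau')|^{1/(r+1)},
\]
where $|\Phi|$ is the full norm of $\Phi$ in $\R^m$, and the maximum is $0$ if $\tau$ has no $(n-1)$-face.
\end{dfn}

Weights increase under inclusion of cells. Since $K$ and the boxes are contractible,
\begin{equation}\label{coh}
H^j(K,G;\Pi)=0\qquad\text{for every $j\ge2$ and every abelian group }\Pi.
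\end{equation}

Pulling back by $x\mapsto x/\rho$ and letting $\rho\downarrow1$, we may assume in all approximation statements that $F$ is defined on $\rho D$ for some $\rho\in(1,2)$. This operation preserves closedness, the cone $\cC$ and the set of helicities.

\begin{lem}\label{Lgrid}
Let $F$ be a closed $\cC$-valued $L^p$ form on $\rho D$. If \textup{(H)} holds, assume that its helicities are integers. Fix an integer $M\ge4$. Along a sequence $h\to0$ there are configurations with $G\subset D$ and $\overline D\subset\operatorname{int}K$, and sets $V_h\subset\rho D$, such that $\Phi\to F$ in $L^p(D)$ and
\begin{equation}\label{bad}
\sum_{\sigma\ \mathrm{bad}}h^m\Lambda_\sigma^p\le C\int_{V_h}|F|^p+o(1),\qquad|V_h|\le\frac CM+o(1).
\end{equation}
If the helicities of $F$ vanish, then $\nu=0$.

If $F$ is not assumed to be $\cC$-valued, the same holds with $G=\emptyset$, except for the bound on $|V_h|$.
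\end{lem}

\begin{proof}
For small $h$, all sets below lie in a fixed domain $D'\Subset\rho D$.

\emph{Step 1: the form $\Phi$.} Let $Q$ run over the cubes of the grid $Mh\Z^m$ contained in $D$, and let $Q'$ be the concentric cube of side $(M-2)h$. If $F$ is not $\cC$-valued, we use the empty family of cubes instead.

Choose $\xi_Q\in\cC$ such that
\[
\eta_Q^p:=\fint_{2Q}|F-\xi_Q|^p\le h+\fint_{2Q}\fint_{2Q}|F(x)-F(y)|^p\,dx\,dy.
\]
A suitable value of $F$ has this property with strict inequality. After a small perturbation we may therefore assume $\xi_Q=P_Q^*\omega_0$ with $P_Q$ onto. The orthonormal normal forms of decomposable covectors and of $2$-covectors allow us to take $|P_Q|^k\le C|\xi_Q|$. By continuity of translations in $L^p$,
\[
E_h:=\sum_Q|Q|\,\eta_Q^p\to0.
\]

Let $F_h$ be the convolution of $F$ with an even mollifier supported in the ball of radius $h$. On $Q$ we have $|F_h-\xi_Q|+h|\nabla F_h|\le C_M\eta_Q$. The Poincar\'e lemma gives a smooth form $\alpha_Q$ on $Q$ with
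\[
d\alpha_Q=\xi_Q-F_h,\qquad|\alpha_Q|+h|\nabla\alpha_Q|\le C_Mh\,\eta_Q.
\]
Take $\chi_Q\in C_c^\infty(\operatorname{int}Q)$ equal to $1$ on $Q'$, with $0\le\chi_Q\le1$ and $|\nabla\chi_Q|\le C/h$. Set
\[
\alpha:=\sum_Q\chi_Q\alpha_Q,\qquad\Phi:=F_h+d\alpha.
\]
Then $\Phi=\xi_Q$ on $Q'$, and $|\alpha|+h|\nabla\alpha|\le C_Mh\,\eta_Q$ on $Q$. In particular $\Phi\to F$ in $L^p(D')$.

\emph{Step 2: the complex.} For $a\in[0,h)^m$, to be chosen, let $K$ consist of the cubes of $a+h\Z^m$ that meet $\overline D$. Moving each coordinate towards $0$ preserves $\overline D$. It follows that $K$ is star-shaped about the origin, and hence contractible.

Let $G_Q$ be the union of the cubes of $K$ contained in $Q'$. These are pairwise disjoint boxes with sides at least $(M-3)h$. For every family $\mathcal B$ of cubes of $K$, Step 1 gives
\begin{equation}\label{supPhi}
\sum_{\sigma\in\mathcal B}h^m\sup_\sigma|\Phi|^p\le C\int_{\bigcup_{\sigma\in\mathcal B}3\sigma}|F|^p+C_ME_h.
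\end{equation}
If (H) fails, take $a=0$ and $G=\bigcup G_Q$, and go to Step 4.

\emph{Step 3: the cochains.} Assume (H). Let $A\in W^{1,p}(\rho D)$ be a potential of $F$, and let $A_h$ be its convolution with the same mollifier. Then $\tilde A:=A_h+\alpha$ is a smooth potential of $\Phi$. Put $\beta:=\tilde A-A$. Since the mollifier is even, $\|A_h-A\|_{L^p(D')}=o(h)$. Therefore
\begin{equation}\label{beta}
\int_{D'}h^{-p}|\beta|^p+|\nabla\beta|^p\to0.
\end{equation}

For almost every $h$ and almost every $a$, all $n$-cells of $K$ are regular for $A$ and satisfy the hypothesis on the helicity. We restrict to such $h$. For the $(n-1)$-cells $\tau$ and the $n$-cells $\sigma$ of $K$, define
\[
\theta_0(\tau):=\int_\tau\beta\wedge S(F,\Phi),\qquad\nu(\sigma):=H(F,\sigma).
\]
By \eqref{diff}, the pair $(\theta_0,\nu)$ satisfies \eqref{cob}.

For every $g\ge0$, the average over $a$ of $\sum_\tau h^m\fint_\tau g$ is at most $C\int_{D'}g$. We can thus choose $a$ so that
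\[
\sum_\tau h^m\fint_\tau\big(h^{-p}|\beta|^p+|\nabla\beta|^p\big)\to0,\qquad\sup_h\sum_\tau h^m\fint_\tau\big(|F|^p+|\Phi|^p\big)<\infty.
\]
Raise \eqref{sob} to the power $p/(r+1)$, sum over $\tau$, and apply H\"older's inequality with exponents $r+1$ and $(r+1)/r$. Since $n=k(r+1)$, we obtain
\begin{equation}\label{Th}
T_h:=h^{m-kp}\sum_\tau|\theta_0(\tau)|^{p/(r+1)}\to0.
\end{equation}

On $G_Q$ we have $\Phi^{r+1}=0$, so $\delta\theta_0=-\nu$ there. Discard the boxes on which $\nu$ is not identically zero, and let $G$ be the union of the others. Each discarded box contains a cell with $|\theta_0(\tau)|\ge1/(2n)$. By \eqref{Th}, the corresponding cubes $Q$ have total volume at most $C_Mh^{kp}T_h\to0$.

On a retained box, $\theta_0$ is a cocycle. Hence $\theta_0=\delta g_Q$ there, with $\max|g_Q|\le C_M\max_{G_Q}|\theta_0|$. Extend $g_Q$ by zero and set $\theta:=\theta_0-\sum_Q\delta g_Q$. This cochain vanishes on $G$ and satisfies \eqref{cob}. Since $\delta g_Q$ is supported on at most $C_M$ cells, and each cell meets at most one box,
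\begin{equation}\label{thetasmall}
h^{m-kp}\sum_\tau|\theta(\tau)|^{p/(r+1)}\le C_MT_h\to0.
\end{equation}

\emph{Step 4: conclusion.} Let $V_h$ be the union of the cubes $3\sigma$ with $\sigma$ bad. The first inequality in \eqref{bad} follows from \eqref{supPhi} and \eqref{thetasmall}. If $F$ is $\cC$-valued, each point of $V_h$ lies within $Ch$ of a hyperplane of the grid $Mh\Z^m$, or within $CMh$ of $\partial D$, or in a cube $Q$ whose box was discarded. This gives the bound on $|V_h|$.
\end{proof}

\section{Periodic approximation on the good cubes}

\begin{lem}\label{Lpsi}
For every $\varepsilon>0$ there are a periodic Lipschitz map $\psi:\R^{kr}\to Y$ and a periodic flat form $\mu$ such that
\[
\psi^*\omega=\omega_0+d\mu,\qquad\fint|d\mu|^p\le\varepsilon^p,
\]
where the average is taken over a period cell.
\end{lem}

\begin{proof}
Let $s\in(0,1)$ be small.

\emph{Case} (S). Choose a smooth map $\psi_0:\R^k/\Z^k\to S^k$ of degree one with $\psi_0^*\omega=f_0\,\omega_0$ and $f_0\ge0$. By Moser's theorem \cite{Mo} there is a diffeomorphism $\phi$ of the torus with $\phi^*((f_0+s)\omega_0)=(1+s)\omega_0$. Then $\psi=\psi_0\circ\phi$ satisfies
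\[
\psi^*\omega=f\omega_0,\qquad f=(1+s)\frac{f_0}{f_0+s}\circ\phi.
\]
We have $0\le f\le1+s$ and $\int f=1$. So $(f-1)\omega_0$ is exact, and $\int|f-1|^p\le\int|f-1|\le2s$.

\emph{Case} (P). We glue copies of the action-angle coordinates of $\CP^r$. Triangulate $\R^r$ by the simplices with vertices
\[
v,\quad v+e_{i_1},\quad\dots,\quad v+e_{i_1}+\dots+e_{i_r},
\]
where $v\in\Z^r$ and $(i_1,\dots,i_r)$ is a permutation. Give the vertex $v$ the colour $c(v)=\sum v_i\bmod(r+1)$. The vertices of each simplex have distinct colours. Let $\lambda_v$ be the piecewise affine hat function at $v$, and put
\[
a_v:=\frac{\lambda_v}{\sqrt{\lambda_v+s}},\qquad z_c(x,t):=\sum_{c(v)=c}a_v(x)e^{2\pi i\,v\cdot t},\qquad\psi:=[z_0:\dots:z_r].
\]
At each point, the sum defining $z_c$ has at most one nonzero term, and $z\ne0$. The map $\psi$ is locally Lipschitz and periodic under $(r+1)\Z^r\times\Z^r$, so it is Lipschitz.

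The pullback of $\omega$ to $\mathbb C^{r+1}\setminus\{0\}$ is the differential of $(2\pi|z|^2)^{-1}\operatorname{Im}(\bar z\cdot dz)$. Hence
\[
\psi^*\omega=\sum_idy^i\wedge dt^i,\qquad y(x):=\frac{\sum_va_v(x)^2\,v}{\sum_va_v(x)^2}.
\]
The function $y(x)-x$ is periodic, and we take $\mu=(y-x)\cdot dt$. As $s\to0$, $a_v^2\to\lambda_v$ uniformly, and the gradients converge boundedly almost everywhere. Since $\sum\lambda_v=1$ and $\sum\lambda_vv=x$, we get $d\mu\to0$ in $L^p_{\rm loc}$.
\end{proof}

Fix $\varepsilon$, the map $\psi$, and a configuration. For $N\in\mathbb N$ we define, on each box of $G$,
\begin{equation}\label{uG}
u_N(x):=\psi(N^{1/k}Px),\qquad\beta_N:=N^{-1}(N^{1/k}P)^*\mu.
\end{equation}
Then, for all cells $\tau\subset G$,
\begin{equation}\label{onG}
\Lip(u_N|_\tau)\le C_\psi(N\Lambda_\tau)^{1/k},\qquad N^{-1}u_N^*\omega=\Phi+d\beta_N,\qquad\|\beta_N\|_{L^\infty(G)}\xrightarrow{N\to\infty}0.
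\end{equation}
The last property holds because $\mu$ has degree $k-1$.

Moreover $|d\beta_N(x)|\le C|P|^k\,|d\mu(N^{1/k}Px)|$. Since $P$ is onto and $d\mu$ is periodic, averaging gives
\begin{equation}\label{gooderr}
\limsup_{N\to\infty}\|N^{-1}u_N^*\omega-\Phi\|_{L^p(G)}\le C\varepsilon\|\Phi\|_{L^p(G)},
\end{equation}
with $C$ independent of $\psi$.

\section{Extension across the bad cubes}

\begin{prop}\label{Pext}
Consider a configuration. Assume either that $\nu=0$, or that $m=n$ and $p<r+1$. For all large even $N$, the map \eqref{uG} extends to a map $u_N:K\to Y$ with the following properties.
\begin{enumerate}
\item $u_N$ is locally Lipschitz away from the centres of the cubes $\sigma$ with $\nu(\sigma)\ne0$. On the boundary of such a cube its Hopf invariant is $N^{r+1}\nu(\sigma)$.
\item For every cell $\tau$ of positive dimension, with the gradient taken along $\tau$,
\begin{equation}\label{energy}
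\fint_\tau|\nabla u_N|^{kp}\le C_\psi(N\Lambda_\tau)^p.
\end{equation}
\item For every $k$-cell $\tau$, $\ N^{-1}\int_\tau u_N^*\omega\to\int_\tau\Phi$ as $N\to\infty$.
\end{enumerate}
The constant $C_\psi$ does not depend on the configuration.
\end{prop}

\begin{proof}
The statement uses only that the weights are positive, increase under inclusion, and dominate $|\Phi|$ and $h^{-k}|\theta|^{1/(r+1)}$. These properties are invariant under dilation, so we may assume $h=1$.

We write $u=u_N$ and $q=kp$, and we allow $C$ to depend on $\psi$. The symbol $o(\cdot)$ refers to $N\to\infty$ with the configuration fixed. As the weights are positive, a term $o(N^b)$ is at most $(N\Lambda_\tau)^b$ for all $\tau$ once $N$ is large. This is how all constants that depend on $K$ will be absorbed.

Let $X_j$ be the union of $G$ and the $j$-skeleton of $K$. We define $u$ on $X_j$ by induction, so that the following two conditions hold.
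\begin{itemize}
\item[(a$_j$)] On each $j$-cell $\tau$ we have $\Lip(u|_\tau)\le C(N\Lambda_\tau)^{1/k}$ if $j\le q$, and \eqref{energy} if $j>q$.
\item[(b$_j$)] $u$ is nullhomotopic on the boundary of each $(j+1)$-cell. The only exceptions are the $n$-cells with $\nu(\sigma)\ne0$, where the Hopf invariant is $N^{r+1}\nu(\sigma)$.
\end{itemize}
On cells of $G$, condition (a$_j$) is part of \eqref{onG}. Send the vertices outside $G$ to $y_0$, and the edges outside $G$ to minimizing geodesics. This settles $j\le1$, because $Y$ is simply connected.

Let $j\ge2$, and assume for now that we are not in the case $j=m=n$, $\nu\ne0$. By (b$_{j-1}$), $u$ has a Lipschitz extension to $X_j$. If $j\le q$, Theorem \ref{TBM} lets us choose it so that (a$_j$) holds.

The classes of $u$ on the boundaries of the $(j+1)$-cells form the obstruction cocycle
\[
\mathfrak o\in C^{j+1}(K,G;\pi_j(Y)).
\]
Given $b\in C^j(K,G;\pi_j(Y))$, we may change the class of $u$ on each $j$-cell $\tau$ by $b(\tau)$, relative to the boundary. This replaces $\mathfrak o$ by $\mathfrak o+\delta b$. By \eqref{coh}, there is always a $b$ with $\mathfrak o+\delta b=0$. If $j\le q$, Lemma \ref{Lins} shows that the change preserves (a$_j$) provided that
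\begin{equation}\label{goal}
\|b(\tau)\|\le C(N\Lambda_\tau)^{1/k}\qquad\text{for all $j$-cells }\tau.
\end{equation}
This is automatic when $\pi_j(Y)$ is finite. For $j=m$ we take $b=0$. Three cases remain.

\smallskip
\emph{Case 1: $j=k$.} Note that $k\le q$. Put
\[
e(\tau):=\int_\tau(u^*\omega-N\Phi).
\]
Then $\delta e=\mathfrak o$ and $|e(\tau)|\le CN\Lambda_\tau$. By \eqref{onG} and Stokes' theorem, $e=o(N)$ on $G$. Lemma \ref{Lround} gives an integer cochain $b$, zero on $G$, with $\delta b=-\mathfrak o$ and $e+b=o(N)$. Thus $|b(\tau)|\le CN\Lambda_\tau$, which is \eqref{goal}. After the change, $\int_\tau(u^*\omega-N\Phi)=o(N)$ for all $k$-cells. Later steps do not alter $u$ on these cells, so (3) is proved.

\smallskip
\emph{Case 2: $k$ is even and $j=n-1\le q$, with $j<m$.} This is the case in which (H) holds. Put $\Psi:=N^{-1}u^*\omega$. It is a closed flat form on $X_{n-1}$, with $|\Psi|\le C\Lambda_\tau$ on each cell $\tau$ of dimension at most $n-1$.

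We claim that $\beta_N$ extends to a flat form $\beta$ on $X_{n-1}$ with
\begin{equation}\label{prim}
d\beta=\Psi-\Phi,\qquad\|\beta\|_{L^\infty(\tau)}\le C\Lambda_\tau\quad\text{whenever }\dim\tau\le n-1.
\end{equation}
Let $f_0$ be the $(k-1)$-cochain given by integration of $\beta_N$ on $G$, and by $0$ elsewhere. The $k$-cochain
\[
\tau\mapsto\int_\tau(\Psi-\Phi)-\delta f_0(\tau)
\]
is a cocycle and vanishes on $G$. It is $o(1)$, by (3) and \eqref{onG}. By \eqref{coh} and finite dimensionality, it equals $\delta f_1$, where $f_1$ vanishes on $G$ and is $o(1)$. On each $(k-1)$-cell $\tau\not\subset G$, let $\beta$ be the constant form with integral $f_1(\tau)$. Then $\int_{\partial\tau}\beta=\int_\tau(\Psi-\Phi)$ for every $k$-cell. Now apply Lemma \ref{Lprim} successively to the cells outside $G$ of dimensions $k,\dots,n-1$. This proves the claim.

Define an $(n-1)$-cochain by
\[
J(\tau):=\int_\tau\beta\wedge S(\Phi,\Psi).
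\]
By \eqref{prim} we have $|J(\tau)|\le C\Lambda_\tau^{r+1}$, and by \eqref{onG} we have $J=o(1)$ on $G$. Let $\sigma$ be an $n$-cell, and let $\tilde A$ be a smooth potential of $\Phi$ on $\sigma$. Then $N(\tilde A+\beta)$ is a potential of $u^*\omega$ on $\partial\sigma$. By \eqref{diff} and \eqref{cob},
\begin{equation}\label{key}
N^{-r-1}\cH(\mathfrak o(\sigma))=\int_\sigma\Phi^{r+1}+\delta J(\sigma)=\delta(\theta+J)(\sigma)+\nu(\sigma).
\end{equation}

Write $\pi_{n-1}(Y)=\Z\zeta\oplus\Gamma$, with $\cH(\zeta)=\kappa$ and $\Gamma$ finite. Split $\mathfrak o=\mathfrak o_1\zeta+\mathfrak o_2$ accordingly, and put
\[
e:=\kappa^{-1}N^{r+1}(\theta+J).
\]
By \eqref{key}, $\delta e=\mathfrak o_1-\kappa^{-1}N^{r+1}\nu$. This cochain vanishes on $G$, and it is integer-valued because $N$ is even. Moreover $|e(\tau)|\le C(N\Lambda_\tau)^{r+1}$, and $e=o(N^{r+1})$ on $G$ since $\theta$ vanishes there.

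Lemma \ref{Lround} gives an integer cochain $b_1$, zero on $G$, with
\[
\delta b_1=-\delta e,\qquad|b_1(\tau)|\le C(N\Lambda_\tau)^{r+1}.
\]
By \eqref{coh} there is a $\Gamma$-valued cochain $b_2$, zero on $G$, with $\delta b_2=-\mathfrak o_2$. Since $(r+1)/n=1/k$, the cochain $b=b_1\zeta+b_2$ satisfies \eqref{goal}. The new obstruction is $\kappa^{-1}N^{r+1}\nu\,\zeta$, which gives (b$_{n-1}$).

\smallskip
\emph{Case 3: $j>q$.} Take any $b$ with $\delta b=-\mathfrak o$, and realize the change by any Lipschitz map. Then (b$_j$) holds. On each $j$-cell $\tau\not\subset G$, identified with $[-1,1]^j$, replace $u$ by
\[
u_t(x):=u\Big(\frac{x}{\max(|x|_\infty,t)}\Big),\qquad0<t\le1.
\]
This map is Lipschitz and homotopic to $u$ relative to the boundary, so (b$_j$) is preserved. Since $j>q$,
\begin{equation}\label{cone}
\int_\tau|\nabla u_t|^q\le C\int_{\partial\tau}|\nabla u|^q+t^{j-q}\int_\tau|\nabla u|^q.
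\end{equation}
For small $t$, condition (a$_j$) follows from (a$_{j-1}$).

\smallskip
Finally, suppose that $j=m=n$ and $\nu\ne0$. Then $q<n$. On the cubes with $\nu(\sigma)=0$ we argue as in Case 3, with $b=0$. On the others we use the homogeneous extension $u(x/|x|_\infty)$, which satisfies \eqref{cone} without the last term.
\end{proof}

\section{Final results and consequences}

\subsection{The strong closures}
\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
We start with the inclusions of the closures in the right-hand sides. Strong limits of closed $\cC$-valued forms are closed and $\cC$-valued.

Assume (H). Forms in $\Omega_{\sm}(\cC)$ have zero helicities, by Stokes' theorem. A form in $\Omega_{p,R}(\cC)$ has a smooth potential $A$ off its singular set, because $k\le m-2$, and $A\wedge F^r$ is closed there. So its helicity on almost every cube is the sum of the enclosed integer charges. Both properties pass to the limit by Lemma \ref{Lhel}(2).

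Conversely, let $F$ belong to the right-hand side in either theorem, and assume that it is defined on $\rho D$. If (H) holds and $p\ge r+1$, its helicities vanish by Lemma \ref{Lhel}(1). Hence the configurations of Lemma \ref{Lgrid} always satisfy the hypothesis of Proposition \ref{Pext}.

Fix $\varepsilon>0$, the map $\psi$ of Lemma \ref{Lpsi}, and $M$. Since $|u^*\omega|\le C|\nabla u|^k$, estimate \eqref{energy} gives
\[
\int_\sigma|N^{-1}u_N^*\omega-\Phi|^p\le C_\psi h^m\Lambda_\sigma^p
\]
on every bad cube. Together with \eqref{gooderr} and \eqref{bad}, this yields
\[
\limsup_{h\to0}\ \limsup_{N\to\infty}\ \|N^{-1}u_N^*\omega-F\|_{L^p(D)}\le C\varepsilon\|F\|_{L^p(D)}+C_\psi\sup_{|V|\le C/M}\|F\|_{L^p(V)}.
\]
The right-hand side is as small as we wish if we choose first $\varepsilon$ and then $M$.

It remains to smooth $u_N$. Let $\Sigma$ be its finite singular set, which is empty in Theorem \ref{T1}. On $\operatorname{int}K\setminus\Sigma$ the map $u_N$ is locally Lipschitz and belongs to $W^{1,kp}$. Mollification with a partition of unity, followed by the nearest point projection onto $Y$, gives smooth maps on this open set that converge to $u_N$ uniformly and in $W^{1,kp}$. Their pullbacks of $\omega$ converge in $L^p$. This proves Theorem \ref{T1}.

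If $\Sigma\ne\emptyset$, the smoothed maps have the same Hopf invariants as $u_N$ around the points of $\Sigma$. After division by $N$, their pullbacks therefore have the integer charges $\nu(\sigma)$. These forms are closed across $\Sigma$ by a cutoff argument, since $p\ge3/2>m/(m-1)$. So they belong to $\Omega_{p,R}(\cC)$.

Finally, for $k=2$ the cone $\cC$ is $\{\xi^{r+1}=0\}$. The last assertion of Theorem \ref{T2} thus follows from Lemma \ref{Lhel}(4).
\end{proof}

\subsection{The weak closure}
\begin{lem}\label{Lweak}
Let $\Theta=\sum_I\Theta_I\,dx^I$ be a closed flat $k$-form on a complex $K\supset D$ of mesh $h$, and let $\varphi\in C_c^\infty(D)$. Then, for every $I$,
\[
\Big|\int\varphi\,\Theta_I\Big|\le C\|\varphi\|_{C^1}\Big(h^{m-k}\sum_{\dim\tau=k}\Big|\int_\tau\Theta\Big|+h\sum_{\dim\tau\ge k}h^m\fint_\tau|\Theta|\Big),
\]
where on each cell $|\Theta|$ is the norm of the restriction.
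\end{lem}

\begin{proof}
We may assume $I=\{1,\dots,k\}$. For $k\le j\le m$ let
\[
s_j:=h^{m-j}\sum_\Pi\int_\Pi\varphi\,\Theta\wedge dx^{k+1}\wedge\dots\wedge dx^j,
\]
where $\Pi$ runs over the $j$-planes of the grid parallel to the first $j$ axes. Then $s_m=\int\varphi\,\Theta_I$.

For $j>k$, the integral over $\Pi$ equals $\int g(t)\,dt$, where
\[
g(t)=\int_{\Pi\cap\{x^j=t\}}\varphi\,\Theta\wedge dx^{k+1}\wedge\dots\wedge dx^{j-1}.
\]
By Stokes' theorem and $d\Theta=0$, the total variation of $g$ is at most $C\|\nabla\varphi\|_\infty\int_{\Pi\cap K}|\Theta|$. Comparing $\int g$ with its Riemann sum on the grid, we get
\[
|s_j-s_{j-1}|\le Ch\|\nabla\varphi\|_\infty\sum_{\dim\tau=j}h^m\fint_\tau|\Theta|.
\]
To estimate $s_k$, replace $\varphi$ on each $k$-cell by its value at the centre. The error is bounded by the same expression with $j=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
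Weak limits of forms in $\Omega_{\sm}(\cC)$ are closed. When (H) holds, their helicities vanish by Lemma \ref{Lhel}(3).

Conversely, let $F\in\Omega_{p,0}$ be nonzero, and first assume that it is defined on $\rho D$. Apply Lemma \ref{Lgrid} with $G=\emptyset$. Then apply Proposition \ref{Pext}, whose constant now involves no $\psi$. For each small $h$, choose $N$ so large that $\Theta:=N^{-1}u_N^*\omega-\Phi$ satisfies
\[
h^{m-k}\sum_{\dim\tau=k}\Big|\int_\tau\Theta\Big|\le h.
\]
By \eqref{energy} and \eqref{bad},
\[
\sum_{\dim\tau\ge k}h^m\fint_\tau|\Theta|^p\le C\|F\|_{L^p(\rho D)}^p.
\]
Lemma \ref{Lweak} shows that $\Theta\rightharpoonup0$ in $L^p(D)$ as $h\to0$. Hence $N^{-1}u_N^*\omega\rightharpoonup F$, with norms at most $C\|F\|_{L^p(\rho D)}$.

We smooth $u_N$ as before. The bound is uniform as $\rho\downarrow1$, and the weak topology is metrizable on bounded sets. A diagonal argument concludes the proof.
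\end{proof}

\subsection{Sharpness of the exponents}
\begin{proof}[Proof of Corollaries \ref{C1} and \ref{C2}]
If (H) fails, density is Theorem \ref{T1}. If (H) holds and $p\ge r+1$, then $\Omega_p(\cC)\subset\Omega_{p,0}$ by Lemma \ref{Lhel}(1), and density follows again. The positive statements in Corollary \ref{C2} follow from parts (2) and (3) of Lemma \ref{Lhel}.

Now let $k$ be even and $m\ge n$. Write $x=(x',x'')\in\R^n\times\R^{m-n}$. Choose a smooth map $w:S^{n-1}\to Y$ with $\cH([w])\ne0$, and put
\[
u(x):=w(x'/|x'|),\qquad F:=u^*\omega.
\]
We have $|F|\le C_w|x'|^{-k}$, so $F\in L^p$ for $p<r+1$. The form $F$ is $\cC$-valued, and it is closed because $n>k+1$. Its helicity is $\cH([w])$ on the cubes parallel to $\R^n$ whose interior meets $\{x'=0\}$. By Theorem \ref{T1}, $F$ is not a strong limit of forms in $\Omega_{\sm}(\cC)$ when $p_*\le p<r+1$. This proves Corollary \ref{C1}.

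Let $p=p_*$, so that $kp=n-1$. Insert a bubble of degree $-1$ into the identity of $S^{n-1}$, on a cap of radius $1/i$. This gives smooth maps $\phi_i:S^{n-1}\to S^{n-1}$ of degree zero that are bounded in $W^{1,n-1}$ and equal to the identity outside the cap.

Since $w\circ\phi_i$ is nullhomotopic, we can make $w(\phi_i(x'/|x'|))$ smooth by changing it on $\{|x'|<t_i\}$. By scaling, the added $(n-1)$-energy tends to zero if $t_i\to0$ fast enough. The resulting smooth maps $u_i$ satisfy $u_i^*\omega\rightharpoonup F$ in $L^{p_*}$.

For every $c\in\R$, the forms $c\,u_i^*\omega$ belong to $\Omega_{\sm}(\cC)\subset\Omega_{p_*,H}$. Their weak limit $cF$ has helicity $c^{r+1}\cH([w])$ on the cubes above, and this is not an integer for suitable $c$. So $\Omega_{p_*,H}$ is not weakly sequentially closed.
\end{proof}

\appendix
\section{Two linear lemmas on cubical complexes}

\begin{lem}\label{Lround}
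Let $K$ and $G$ be as in Definition \ref{Dconf}, and let $j\ge2$. Let $e$ be a real $j$-cochain on $K$ such that $\delta e$ is integer-valued and vanishes on $G$. Then there is an integer $j$-cochain $b$, zero on $G$, with
\[
\delta b=-\delta e,\qquad\max_K|e+b|\le C_{K,G}\big(1+\max_G|e|\big).
\]
\end{lem}

\begin{proof}
The cochain $\delta e$ is an integer cocycle of the pair $(K,G)$. By \eqref{coh} there is an integer cochain $b_0$, zero on $G$, with $\delta b_0=-\delta e$.

On $G$ the cochain $e$ is a cocycle. So $e=\delta f$ there, with $\max|f|\le C_G\max_G|e|$. Extend $f$ by zero. Then $e+b_0-\delta f$ is a real cocycle of the pair. By \eqref{coh} it equals $\delta g$, with $g$ zero on $G$. Take $b:=b_0-\delta\lfloor g\rfloor$. Then $e+b=\delta f+\delta(g-\lfloor g\rfloor)$, which gives the bound.
\end{proof}

\begin{lem}\label{Lprim}
Let $\tau$ be a unit cube of dimension $j$, with $k\le j\le m$. Let $\Theta$ be a closed flat $k$-form on $\tau$, and let $\beta$ be a flat form on $\partial\tau$ with $d\beta=\Theta|_{\partial\tau}$. If $j=k$, assume also that $\int_{\partial\tau}\beta=\int_\tau\Theta$. Then $\beta$ extends to a flat primitive of $\Theta$ on $\tau$, with
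\[
\|\beta\|_{L^\infty(\tau)}\le C\big(\|\beta\|_{L^\infty(\partial\tau)}+\|\Theta\|_{L^\infty(\tau)}\big).
\]
\end{lem}

\begin{proof}
Pull $\beta$ back by the radial projection onto $\partial\tau$, and multiply by a Lipschitz cutoff that vanishes near the centre and equals $1$ on $\partial\tau$. This gives an extension $\tilde\beta$ such that $\tilde\beta$ and $d\tilde\beta$ obey the required bound.

The form $\Theta-d\tilde\beta$ is closed and restricts to zero on $\partial\tau$. It is exact relative to $\partial\tau$, since $H^k(\tau,\partial\tau;\R)=0$ for $j>k$, and since its integral vanishes for $j=k$.

We now use the coisoperimetric inequality for flat forms \cite[Section 2]{BM}. It states that, on a fixed finite simplicial pair, every relatively exact flat form has a relative primitive whose $L^\infty$ norm is at most a constant times its own. Adding such a primitive to $\tilde\beta$ proves the lemma.
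\end{proof}

\end{document}
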